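# Infinite vortex lines in a random wavefield.

Claude

*Autonomous unpublished manuscript*

*Abstract*

The zero lines, or vortices, of a Gaussian random complex wavefield in three dimensions are either closed loops or infinite lines. Simulations have long indicated infinite lines, but their existence does not seem to have been proved for any stationary Gaussian field in $\mathbb R^3$ with decaying correlations. It is proved here for a field whose correlations have finite range. More generally, every wavefield whose correlations decay at least as a power, including the isotropic monochromatic and thermal ones, has infinite lines once a suitable independent Gaussian field of arbitrarily small power is added. The infinite lines have positive length per unit volume, and on average at least of order $r^{1-\varepsilon}$ of them meet a ball of radius $r$. The proof converts the tracing of lines into an electrical problem by conditioning on the closed loops. The added field is anisotropic, and the exactly isotropic case remains open.

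## 1. *Introduction*

The vortices of a complex scalar field $\psi$ are the curves on which it vanishes, oriented along $\nabla\mathrm{Re}\,\psi\times\nabla\mathrm{Im}\,\psi$. For Gaussian random waves their local statistics are known exactly. These include their density and curvature [Berry and Dennis 2000], and the rates at which they reconnect and at which loops are born and die [Hannay 2017]. Reconnections continually join loops and split them, but local rates do not reveal the outcome. Does the tangle consist of loops only, or do some lines go on for ever?

By a *wavefield* will be meant a centred, circularly symmetric, stationary complex Gaussian field on $\mathbb R^3$ whose power spectrum has finite moments of all orders. The decay condition to be placed on a correlation function $C(\mathbf r)=\langle\psi_0(\mathbf r)\psi_0^*(0)\rangle$ is

$$|\partial^\beta C(\mathbf r)|\le A(1+|\mathbf r|)^{-\alpha}\qquad(|\beta|\le 8).\tag{1}$$

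**Theorem.** *Given $A,\alpha,\varepsilon,p>0$, there is a wavefield $\varphi$, with compactly supported correlation function and with power spectrum $\Phi$ obeying $\int(1+|\mathbf k|)^p\,d\Phi<\varepsilon$, that has the following property. Let $\psi_0$ be any independent wavefield obeying (1), and $c$ any complex constant with $|c|\le A$. Then, with probability one,*

$$\psi=c+\psi_0+\varphi$$

*has infinitely many infinite vortex lines, with positive length per unit volume. For all large $r$, and a positive constant,*

$$\langle\text{number of infinite lines meeting a ball of radius }r\rangle\ \ge\ \mathrm{const}\cdot r^{1-\varepsilon}.\tag{2}$$

One special case is $\psi_0=0$, $c=0$. It gives a wavefield with finite correlation range and infinite vortex lines. For large $|c|$ the field $c+\varphi$ has only loops, because the unit cubes on which $|\varphi|$ reaches $|c|$ then form a subcritical finite-range percolation. Both of the phases described by [Nahum and Chalker 2012] therefore occur.

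Another case is any isotropic $\psi_0$ whose spectrum also has a finite moment of some negative order. Its correlation function is an average of $\sin(kr)/kr$, and (1) follows. The monochromatic and Planck spectra are examples. Time plays no part in the theorem, so for any dispersion relation it applies at each fixed instant.

The previous evidence has been mainly numerical. Infinite lines were seen in a model of cosmic strings by [Vachaspati and Vilenkin 1984]. In simulated optical speckle they make up about three quarters of the tangle, and have Brownian scaling [O'Holleran et al 2008, Taylor 2017]. A field theory explaining this was given by [Nahum and Chalker 2012]. For a lattice version, [Sheffield and Yadin 2014] proved that for some parameters long lines occur on every scale, and asked whether infinite ones exist.

Infinite nodal *surfaces* of real fields were established by [Duminil-Copin et al 2023], using the monotonicity of excursion sets. Lines have no such monotonicity. They do not branch, and one reconnection changes the whole future of a line. For lattice models sharing this difficulty there are infinite lines in five or more dimensions [Elboim and Sly 2022], and very long ones in four [Elboim et al 2025]. Ordering of the Heisenberg ferromagnet, which corresponds to weighting each loop by two, has recently been proved in three [OpenAI 2026].

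The easier problem of a network with randomly paired edges is treated first, in section 2. The estimate obtained there holds however the lines are connected outside a controlled region. This is essential in section 3, where the network is found inside a wavefield, most of which is not controlled at all. Checks and limitations are in section 4, and two supporting arguments are in the appendices.

## 2. *Random network in three dimensions: circuits and open lines*

A *network* is a finite directed graph, with multiple edges and self-edges allowed, that is balanced: as many edges enter each vertex as leave it. One or two vertices are *terminals*. At every other vertex the entering edges are paired with the leaving ones, uniformly at random and independently. The edges are thereby divided into *open lines*, which run from a terminal to a terminal, and closed *circuits*. An edge $e$ runs from $e^-$ to $e^+$. For a set $V$ of edges and a real function $h$ on the vertices, put

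$$D_V(h)=\tfrac12\sum_{e\in V}\big(h(e^+)-h(e^-)\big)^2 .$$

*The flux formula.* Let the terminals be $*$ and $\partial$. Condition on the circuits, and on any lines from $*$ back to $*$ that have already been traced. The set $V'$ of remaining edges is balanced, and its pairing is uniform among those making no circuit. Then the conditional probability that $e\in V'$ lies on a line begun at $*$ depends only on $e^-$. Calling it $h(e^-)$, with $h(*)=1$, $h(\partial)=0$, and $h=0$ at any other vertex untouched by $V'$, the conditional mean flux is

$$\langle\text{number of lines from }*\text{ to }\partial\rangle=\sum_{e\in V':\,e^+=*}\big(1-h(e^-)\big)=D_V(h).\tag{3}$$

To justify this, take two edges of $V'$ leaving one non-terminal vertex. If they lie on the same line they have the same origin. If they lie on different lines, exchange their predecessors. The two lines swap their continuations and no circuit is created. This involution preserves probability and exchanges the origins of the two edges, so $h$ is well defined.

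Lines begun at $*$ enter each non-terminal vertex $v$ as often as they leave it. Hence $\sum_{e^+=v}(h(v)-h(e^-))=0$. By balance, $D_{V'}(h)=\sum_e h(e^+)(h(e^+)-h(e^-))$, and only the terms with $e^+=*$ survive. Their sum is the mean number of lines from $\partial$ to $*$, which by balance equals the mean number from $*$ to $\partial$. This proves (3). The formula is a relative of the correspondence between Euler tours and spanning trees [van Aardenne-Ehrenfest and de Bruijn 1951].

*The circuit inequality.* Now let $\partial$ be the only terminal. Let $U$ be the set of edges on circuits, and $V$ the rest. Call a set $X$ of non-terminal vertices *$\kappa$-grounded* if

$$\sum_{x\in X}h(x)^2\le\kappa^2D_V(h)\qquad\text{whenever }h(\partial)=0.\tag{4}$$

This is a random event, since $V$ is random. If one leaving edge $e_x$ is specified at each $x\in X$, then

$$\mathrm{Prob}(\text{every }e_x\in U,\text{ and }X\text{ is }\kappa\text{-grounded})\le\kappa^{|X|}.\tag{5}$$

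For the proof, divert each $e_x$ through a new terminal $*$, so that it becomes two edges. Reveal the circuits of this new network. Then trace the lines leaving $*$ one at a time in random order, stopping if one reaches $\partial$.

On the event in (5) all these lines return to $*$, and the remaining set $V'$ always contains $V$. So (4) holds at every stage with $V'$ in place of $V$, and this last condition is determined by what has been revealed. Suppose it holds at a stage when $j$ lines remain. The function $h$ of (3) has $D_{V'}(h)\le j$. The $j$ remaining edges into $*$ come from distinct members of $X$. The probability that the next line returns is therefore

$$\frac1j\sum_{e\in V':\,e^+=*}h(e^-)\le\Big(\frac1j\sum_{x\in X}h(x)^2\Big)^{1/2}\le\kappa .$$

Multiplying over the stages gives (5).

Thus circuits are rare wherever the open lines conduct well, and the open lines conduct well wherever circuits are rare. A similar circle of implications was closed for a supersymmetric spin model by [Disertori et al 2010]. Here it will be closed by examining only the outer frontier of a bad region, using the binary trees familiar from percolation renormalization, as in [Ráth 2015].

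*The hierarchy.* Take a subset of $\mathbb Z^3$, whose points are the *sites*, or cells of level 0, with their usual adjacency. The cells of level $j$ are grouped into disjoint cells of level $j+1$, of which they are the *children*. Each level has an adjacency relation, with at most six neighbours per cell. A nested sequence of cells $Q_0\subset Q_1\subset\cdots$, with $Q_j$ of level $j$, exhausts the sites.

Numbers $\tau_j,N_j,\beta_j$ describe the geometry, as follows. One cell of level $j+1$, or two adjacent ones, have at most $N_j$ children altogether. If at most $\tau_j$ children of each are deleted, the rest form a nonempty connected graph. In the case of two cells, any function $u$ on this graph has averages $\bar u,\bar u'$ over the two cells obeying

$$(\bar u-\bar u')^2\le\beta_j\sum_{\text{adjacent }Q,Q'}\big(u(Q)-u(Q')\big)^2.\tag{6}$$

The values needed, with one exceptional level $m_0$, are

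$$(\tau_j,N_j,\beta_j)=(1,\,2L^3,\,C_1/L)\quad(j\ne m_0),\qquad(\tau_{m_0},N_{m_0},\beta_{m_0})=(0,\,N_*,\,N_*).\tag{7}$$

The exceptional values hold for any connected graphs with at most $N_*$ vertices, by Cauchy–Schwarz along a path.

The ordinary values hold, with an absolute constant $C_1\ge1$, when the children of each cell form an $L\times L\times L$ grid with at most one missing, adjacent cells share a face, and $L\ge3$. After deletion there are at most two holes per cell. A three-dimensional rectangular grid with all sides at least 2 stays connected when two vertices are removed. So nearby remaining vertices are joined by remaining paths of bounded length. Filling each hole with a neighbouring value of $u$ therefore multiplies the sum in (6) by at most a constant. The Poincaré inequality for the full $L\times L\times2L$ grid has a constant of order $L^2$, and each average involves at least $L^3/2$ terms. This gives (6).

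A *witness set* of a site is the site itself. A witness set of a cell of level $j+1$ is a union of witness sets of $\tau_j+1$ different children. Its size $s_m$ at level $m$ is $2^m$ for $m\le m_0$, and $2^{m-1}$ thereafter.

*The infinite network.* A random set of sites is declared *sound*. Each sound site is a vertex with $3M$ entering and $3M$ leaving edges. Adjacent sound sites are joined by at least $M$ edges, in either direction. The other edges are arbitrary, and may run to or from infinity. Conditionally on the sound sites and the edges, the pairings are independent and uniform. Take $L\ge48C_1$, and put

$$\varepsilon_0=\frac1{160L^6},\qquad\kappa=\frac{60L^{3/2}}{\sqrt M},\qquad\text{with }M\text{ so large that }6\kappa\le\varepsilon_0.\tag{8}$$

**Proposition.** *Let $m_0$ be sufficiently large, given $L$ and $N_*$. Suppose that every subset $F$ of a witness set obeys*

$$\mathrm{Prob}(\text{no site of }F\text{ is sound})\le\varepsilon_0^{|F|}.\tag{9}$$

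*Then the mean number of edges leaving sound sites of $Q_m$, whose continuation never again reaches such a site, is at least $\mathrm{const}\cdot(L/6C_1)^m$. The positive constant depends only on $L,M,N_*,m_0$.*

The choice of $m_0$ is made first. Define $R_j=\prod_{i<j}6\beta_i$. Since $6\beta_i\le1/8$ at ordinary levels, a large $m_0$ ensures

$$1+9\sum_{j\ge0}(2^jN_jR_j)^{1/2}\le30L^{3/2},\qquad\prod_{j\ge0}N_j^{1/s_j}=(2L^3)^2N_*^{2^{-m_0}}\le8L^6.\tag{10}$$

If $w_j$ is the largest number of witness sets of a cell of level $j$, then $w_{j+1}\le(N_jw_j)^{\tau_j+1}$. So (10) gives $w_m\le(8L^6)^{s_m}$. The rest of the proof has four steps.

*(i) Good cells conduct.* Fix a large cell $\Lambda$ of the sequence $Q_j$. Merge infinity and all sound sites outside $\Lambda$ into one terminal $\partial$, discarding edges from $\partial$ to itself. Call a sound site of $\Lambda$ *clogged* if more than $M/2$ of its leaving edges are in $U$. A site is *bad* if it is unsound or clogged. A cell of level $j+1$ is bad if it has more than $\tau_j$ bad children. All other sites and cells are *good*.

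Let $h$ vanish at $\partial$, and so at sound sites outside $\Lambda$. Let $E(h)$ be the sum of $(h(x)-h(x'))^2$ over adjacent pairs of sound sites of which at least one is good. Write $E_\Sigma$ for the part with both sites in a region $\Sigma$. As many edges of $U$ enter a vertex as leave it, and no edge of $U$ touches $\partial$. So each such pair meeting $\Lambda$ is joined by at least $M/2$ edges of $V$, and

$$D_V(h)\ge\tfrac14M\,E(h).\tag{11}$$

For a good site put $h_x=h(x)$. For a larger good cell $Q$, let $h_Q$ be the average of these quantities over its good children. Adjacent good cells of level $j$ obey

$$(h_Q-h_{Q'})^2\le R_jE_{Q\cup Q'}(h).$$

This follows by induction from (6), since each pair of sites lies in at most six unions of adjacent cells.

Now let $\Sigma$ be one cell of level $j+1$, or two adjacent ones. Suppose that a good child $G$ is joined, through good children in $\Sigma$, to the good children of a good cell $G'\subset\Sigma$ of level $j+1$. Cauchy–Schwarz along the joining paths, followed by averaging, gives

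$$(h_G-h_{G'})^2\le6N_jR_j\,E_\Sigma(h).\tag{12}$$

*(ii) A bad region has a grounded frontier.* Every bad cell has a witness set of bad sites. Outside $\Lambda$ only unsound sites are bad, so

$$\mathrm{Prob}(Q_m\text{ is bad})\le(8L^6)^{s_m}\varepsilon_0^{\,s_m-|\Lambda|}.$$

This is summable. So if any $Q_m$ is bad, there is almost surely a largest one. Its parent is good, and therefore it has an adjacent good sibling.

Consider any bad cell $B$ of level $j+1$ adjacent to a good cell $G$. Among the good children of $B\cup G$, take the connected cluster containing those of $G$. At least $\tau_j+1$ bad children of $B$ are adjacent to this cluster. For if there were at most $\tau_j$, they could be deleted along with the bad children of $G$. The graph left would be connected and would still contain a bad child of $B$. The first bad child on a path to it from the cluster would be one of those deleted, which is a contradiction.

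Choose $\tau_j+1$ such bad children, each with a good neighbour in the cluster. Start at $Q_m$ with its good sibling, and repeat the choice down to level 0. The result is a witness set $F$ of bad sites. For $x\in F$ and $j\le m$, let $B_j(x)$ be the chosen bad cell containing $x$, and $G_j(x)$ its chosen good neighbour. For $j>m$ put $G_j(x)=Q_j$. Since $h$ has finite support, $h_{Q_j}\to0$. Thus, for $x$ in the set $X$ of sound members of $F$,

$$h(x)=\big(h(x)-h_{G_0(x)}\big)+\sum_{j\ge0}\big(h_{G_j(x)}-h_{G_{j+1}(x)}\big).\tag{13}$$

The square of the first term, summed over $X$, is at most $E(h)$.

For $j<m$, apply (12) to the $j$th term with $\Sigma=B_{j+1}(x)\cup G_{j+1}(x)$. Each such region serves at most $2^{j+1}$ sites $x$, and each pair of sites lies in at most six of the regions. For $j\ge m$, use $\Sigma=Q_{j+1}$ and $|X|\le2^j$. In both cases the summed square is at most $72\cdot2^jN_jR_jE(h)$.

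The triangle inequality in $\ell^2(X)$, with (10) and (11), now shows that $X$ is $\kappa$-grounded.

*(iii) A grounded frontier is unlikely.* Condition on the sound sites and the edges. For a fixed set $X$ of sound sites of $\Lambda$, choose each $e_x$ independently and uniformly from the $3M$ possibilities. At a clogged site it falls in $U$ with probability at least $1/6$. By (5), the probability that $X$ is wholly clogged and $\kappa$-grounded is at most $(6\kappa)^{|X|}$.

Sum over $m$, over witness sets $F$, and over subsets $X\subset F$, using (9) for $F\setminus X$. This gives, uniformly in $\Lambda$,

$$\mathrm{Prob}(\text{some }Q_m\text{ is bad})\le\sum_m\big(8L^6(\varepsilon_0+6\kappa)\big)^{s_m}\le\sum_m10^{-s_m}<\tfrac14.\tag{14}$$

*(iv) The escaping flux.* Fix $Q_m\subset\Lambda$ and merge its sound sites into a second terminal $*$. The new set $V'$ of edges on open lines contains $V$. Let $h$ be the function in (3). When all the $Q_j$ are good, (12) gives

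$$1=h_{Q_m}\le\sum_{j\ge m}\big(6N_jR_jE(h)\big)^{1/2}.$$

Hence $D_{V'}(h)\ge D_V(h)\ge\mathrm{const}\cdot(L/6C_1)^m$. By (3) and (14), the mean number of lines from $*$ to $\partial$ has a lower bound of the same form.

Finally let $\Lambda$ grow. A line that returns to a sound site of $Q_m$ visits finitely many sites on the way, so it eventually ceases to be counted. Bounded convergence proves the proposition.

## 3. *Random wavefield in three dimensions: infinite vortex lines*

The field $\varphi$ will have two parts. One is a finite sum of plane waves with slowly varying Gaussian amplitudes. In certain rare but connected regions it imitates a periodic pattern, whose vortices supply the edges of the network. The other is a short-range noise, which supplies the pairings.

Fix an integer $L\ge48C_1$ with $L^\alpha\ge4$ and $L^\varepsilon\ge6C_1$, and take $\varepsilon_0$ and $M$ from (8). Let $q\not\equiv0$ be smooth and supported in the ball of radius $1/100$, and let $W$ be complex white noise. The noise is $\nu=\sigma_0\,q*W$, with $\sigma_0>0$ so small that it contributes less than $\varepsilon/2$ to the spectral moment in the theorem.

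The noise makes $(\psi,\nabla\psi)$ nondegenerate. By Bulinskaya's lemma [Azaïs and Wschebor 2009, ch. 6], zero is then almost surely a regular value of $\psi$. So every vortex is either a smooth closed loop or a smooth line going to infinity at both ends.

*The pattern.* Write $\mathbf r=(w,z)$, with $w$ a complex horizontal coordinate. Let $f$ be smooth, real and of period 1, with $f(u)=u$ for $|u|\le\frac14$, vanishing only on $\frac12\mathbb Z$, where its zeros are simple. Put $S(w)=f(\mathrm{Re}\,w)+if(\mathrm{Im}\,w)$.

Let $n$ be an integer, to be chosen later, and let $T=n+1$. Take a smooth staircase $\theta$, zero on $[0,n]$, with $\theta(z+T)=\theta(z)+1$. For $l=1,\dots,3M$ put $v_l=l\lambda(1+i)$, with $\lambda>0$ small, and let $d_l$ take each of the values $1,i,0$ exactly $M$ times. The pattern is

$$\Psi(w,z)=\prod_{l=1}^{3M}S\big(w-v_l-\theta(z)d_l\big).\tag{15}$$

Different factors have no common zeros. For in $v_l-v_{l'}+\theta(d_l-d_{l'})$, one of the real part, the imaginary part and their sum is independent of $\theta$, and is small but nonzero. The vortices of $\Psi$ are therefore disjoint nondegenerate graphs over $z$.

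The pattern is periodic under the translations

$$Px=\big(x_1+ix_2,\;T(x_1+x_2+x_3)\big),\qquad x\in\mathbb Z^3.$$

The *tube* of $x$ is $Px+[-\frac15,\frac15]^2\times[0,n]$. In it, measuring position from $Px$, the pattern is just $\prod_l(w-v_l)$, with $3M$ straight vortices directed upwards. On leaving the tube these divide into three groups of $M$, which enter the tubes of $x+e_1$, $x+e_2$ and $x+e_3$, where the $e_i$ are the lattice unit vectors. All this happens within

$$\Omega_x=Px+[-2,2]^2\times[0,T].$$

Cut each tube into $n$ *junctions* of unit height. At the centre of each place concentric cubes $I\subset I'$ of sides $0.2$ and $0.3$. Let $b\ge0$ be a sum of translates of one smooth bump, positive exactly in the interiors of the cubes $I$. The field to be imitated is $\Psi/(b+t)$, with $t>0$ small. It has the same vortices as $\Psi$, but is so strong outside the cubes $I$ that noise can rearrange them only inside.

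Split $W$ into its restrictions to the cubes $I'$ and the remainder. Correspondingly $\nu=\nu_{\rm out}+\sum_J\nu_J$. The terms are independent, and each $\nu_J$ is supported strictly inside its junction $J$.

*The field.* Once $n$ and $t$ are fixed, choose a trigonometric polynomial $\sum_{\mathbf k}a^0_{\mathbf k}e^{i\mathbf k\cdot\mathbf r}$ within 1 of $\Psi/(b+t)$ in the $C^2$ norm. Define

$$\varphi(\mathbf r)=\nu(\mathbf r)+\sum_{\mathbf k}a_{\mathbf k}(\delta P^{-1}\mathbf r)\,e^{i\mathbf k\cdot\mathbf r},\qquad\delta=L^{-m_0}\le\tfrac1{50}.\tag{16}$$

Here the $a_{\mathbf k}$ are wavefields of finite range, independent of each other and of $\nu$. So $\varphi$ is itself a wavefield of finite range. In particular it is stationary under all translations, the lattice being only a device for examining it.

Write $a=(a_{\mathbf k})$. Call a unit lattice cube *favourable* if $\|a-a^0\|_{C^2}\le\eta$ on the cube enlarged by $1/10$ on every side. The set $\delta P^{-1}\Omega_x$ is within $5\delta$ of $\delta x$ in each coordinate. So $\eta$ can be fixed, independently of $\delta$, to ensure that when $\delta x$ is in a favourable cube, the sum in (16) is within 2 of $\Psi/(b+t)$ in $C^2(\Omega_x)$.

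Appendix A constructs the $a_{\mathbf k}$, independently of $\delta$, with spectral moments up to any given order as small as desired. The sum in (16) can thus be made to contribute less than $\varepsilon/2$ to the moment in the theorem, for every $\delta\le1$. The appendix also shows that, with probability at least $\frac12$, there is a hierarchy of type (7) whose sites $x$ all have $\delta x$ in favourable cubes. Its $N_*$ does not depend on $m_0$. Its cell $Q_m$ lies within $\mathrm{const}\cdot L^m$ of the origin, and its witness sets are sparse:

$$\sum_{x'\in F}(1+|x-x'|)^{-\alpha}\le C_2\qquad(x\in F),\tag{17}$$

with $C_2$ depending only on $L$ and $\alpha$. Condition from now on upon amplitudes $a$ for which this hierarchy exists. It remains to choose $n$ and $t$, and to identify the network.

*Noisy sites.* Call a site $x$ *noisy* if the $C^2$ norm of $c+\psi_0+\nu_{\rm out}$ on a unit cube, averaged over the $16T$ unit cubes of $\Omega_x$, exceeds $H$. By (17) and appendix B, $H$ can be chosen so that every subset $F$ of a witness set obeys

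$$\mathrm{Prob}(\text{all of }F\text{ is noisy})\le(\varepsilon_0/2)^{|F|}.\tag{18}$$

This $H$ depends only on $A,\alpha,L$ and the law of $\nu$. It does not depend on $n$.

For a site that is not noisy one has, on $\Omega_x$,

$$(b+t)\psi=\Psi+(b+t)\Big(g+\sum_J\nu_J\Big),\tag{19}$$

where $g$ is determined by $c,\psi_0,a$ and $\nu_{\rm out}$. Its $C^2$ norm is at most $32nH+2$ throughout $\Omega_x$. On at least half the junctions of $x$, to be called the *calm* ones, the norm is at most $64H+2$.

Outside the supports of $b$ and the $\nu_J$, the right side of (19) is $\Psi+tg$. For $t$ small, given $n$ and $H$, the implicit function theorem has two consequences. Vortices cross the boundary of each junction of $x$ only at $3M$ points of its base and $3M$ of its top, near the points $v_l$, and going upwards. On leaving the tube they run, $M$ each, to the bases of the next three tubes. Each junction thus performs a permutation of the labels $l$, and the tube performs the product of these permutations.

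*Uniform pairings.* Condition also on $\psi_0$ and $\nu_{\rm out}$, so that the junction permutations are independent. There is a $\gamma>0$, independent of $n$, such that for all small $t$

$$\mathrm{Prob}(\text{a given calm junction performs }\pi)\ge\gamma\qquad\text{for every permutation }\pi.\tag{20}$$

The justification combines the barrier method of [Nazarov and Sodin 2009] with the representation of a braid by the roots of a polynomial [Dennis et al 2010]. For each $\pi$, choose non-colliding smooth paths $v_l(z)$ from $v_l$ to $v_{\pi(l)}$. Keep them in $|w|\le6M\lambda$, and let them move only within height $1/20$ of the centre of the junction. Let $0\le\chi(w)\le1$ be smooth, equal to 1 for $|w|\le1/40$ and to 0 for $|w|\ge1/20$. Put

$$\Psi_\pi=(1-\chi)\prod_l(w-v_l)+\chi\prod_l\big(w-v_l(z)\big).$$

Take $\lambda$, depending on $M$ only, so small that both products are within $\frac12|w|^{3M}$ of $w^{3M}$ for $|w|\ge1/40$. The zeros of $\Psi_\pi$ in the junction are then exactly the chosen braid, and they are nondegenerate. Every function sufficiently $C^1$-close to $\Psi_\pi$ therefore performs $\pi$.

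The difference $\Psi_\pi-\Psi$ has compact support in the interior of $I$, where $b>0$. By (19),

$$(b+t)\psi-\Psi_\pi=b\Big(\nu_J+g-\frac{\Psi_\pi-\Psi}{b}\Big)+t(g+\nu_J).$$

At calm junctions the functions $(\Psi_\pi-\Psi)/b-g$ form a precompact family in $C^1(I)$. By appendix B, $\nu_J$ approximates any given one of them to the required accuracy with probability at least some $2\gamma>0$. Except with probability $\gamma$, the $C^1$ norm of $\nu_J$ is below a fixed bound, and then the last term is negligible for small $t$. This proves (20).

By (20), the law of a calm junction's permutation is a mixture in which the uniform law has weight at least $\gamma$. A product of independent permutations is uniform if any one factor is. Choose $n$ with $(1-\gamma)^{n/2}\le\varepsilon_0/2$, and then $t$ small enough for the requirements above. The conditional law $\mu_x$ of the permutation performed by the tube of a non-noisy site now obeys

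$$\mu_x(\pi)\ge\frac{1-\varepsilon_0/2}{(3M)!}.$$

Using independent auxiliary randomness, *accept* a non-noisy site that performs $\pi$ with probability $(1-\varepsilon_0/2)/((3M)!\,\mu_x(\pi))$. Acceptances are then conditionally independent, each of probability $1-\varepsilon_0/2$, and the permutation of an accepted site is exactly uniform. Declare the accepted sites of the hierarchy sound. With (18), this gives (9).

Condition finally on which sites are sound, and on the $\nu_J$ in all other tubes. This determines $\psi$ outside the sound tubes. It therefore determines the vortex arcs that join these tubes to each other or to infinity, and these arcs are the edges. The pairings inside the sound tubes remain independent and uniform. With $m_0$ large, all the hypotheses of the proposition hold.

*The infinite lines.* An edge counted in the proposition cannot lie on a closed loop. Two such edges cannot lie on the same line, since each is its line's last exit from the sound tubes of $Q_m$. These tubes lie within $\mathrm{const}\cdot L^m$ of the origin, and $L/6C_1\ge L^{1-\varepsilon}$. Since the hierarchy exists with probability at least $\frac12$, (2) follows.

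A stationary Gaussian field whose correlations tend to zero is ergodic [Adler 1981, Theorem 6.5.4]. The total number of infinite lines is thus almost surely constant, and by (2) it is infinite. Their mean length in a unit cube is positive, since otherwise stationarity would leave none anywhere. It is finite by the Kac–Rice formula, and by the ergodic theorem it is almost surely their length per unit volume. This completes the proof of the theorem.

## 4. *Checks, and limitations*

The flux formula can be checked by hand on a chain $*,v,v',\partial$ with one edge each way between neighbours. Each inner vertex transmits or reflects with probability $\frac12$, so the mean flux is $\frac14$. In terms of (3), with probability $\frac14$ both vertices reflect, and removing the resulting circuit disconnects the chain. Otherwise $h=(1,\frac23,\frac13,0)$ and $D=\frac13$. The mean is again $\frac34\cdot\frac13=\frac14$.

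The dimension enters through $\beta_j=C_1/L$. For a plane grid $\beta_j$ would be of order one, and the sum in (10) would diverge. The exponent in (2) agrees, up to $\varepsilon$, with Brownian scaling. A Brownian line has length of order $r^2$ in a ball of radius $r$, so a total length of order $r^3$ needs of order $r$ lines. Brownian scaling itself is not proved here.

The choices are not circular. Their order is: $L$; $M$; the noise; $H$; $\lambda$ and $\gamma$; $n$; $t$; the trigonometric polynomial and $\eta$; the amplitudes and $N_*$; and finally $m_0$.

The field $\varphi$ is specially designed, and is neither isotropic nor monochromatic. The lower bound obtained for the density of infinite lines is minute, and it is not uniform as $\varepsilon\to0$. So the theorem does not decide the question for an unperturbed isotropic field, nor account for the observed fraction of three quarters.

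## *Appendix A. Weak amplitudes whose favourable cubes percolate*

Take

$$a(\boldsymbol\rho)=\sigma_1\,\xi_1(\rho_1/\ell,\rho_2/\ell,\rho_3)+\sigma_2\,\xi_2(\boldsymbol\rho),\tag{A1}$$

where all components of $\xi_1$ and $\xi_2$ are independent copies of $q*W$. Fix $\sigma_1>0$ small enough for the required moment bound to hold for all $\sigma_2\le\sigma_1$ and $\ell\ge1$. The first term will provide rare but very wide favourable floors, and the second will provide rods joining them. Write $\Delta$ for $a^0$ minus the first term, so that $a-a^0=\sigma_2\xi_2-\Delta$. Norms on cubes refer to the enlarged cubes.

*Floors.* For $y\in\mathbb Z^3$, with $k=y_1+y_2+y_3$, define the block

$$K_y=\Big(\ell\,(y_1-\tfrac k2,\;y_2-\tfrac k2)+[0,\ell]^2\Big)\times[kZ,(k+1)Z],$$

where $\ell$ is an even integer and $Z$ a positive integer. The blocks tile space. The three blocks $K_{y+e_i}$ lie over different quarters of $K_y$, and the three blocks $K_{y-e_i}$ lie under different quarters.

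For any vertical column of unit cubes, let $\chi$ be a smooth cutoff equal to 1 on the enlarged column and supported within distance 1 of the column. Its derivatives up to third order can be bounded by absolute constants. Fix $\eta'\le\eta/4$ so that $\|\Delta\|_{C^2}\le\eta'$ on a cube implies $\|(1-\chi)\Delta\|_{C^2}\le\eta/4$ there. The *floor* of a block is its lowest horizontal layer of unit cubes throughout which $\|\Delta\|_{C^2}\le\eta'$, if there is one.

A layer corresponds to a single unit cube for $\xi_1$. By appendix B it meets this condition with probability bounded below, independently of $\ell$. Alternate layers are independent. So for large $Z$, and then large $\Gamma$, the following has probability as near 1 as desired, uniformly in $\ell$. The four blocks $K_y,K_{y+e_i}$ have floors, and $\|\Delta\|_{C^3}\le\Gamma$ within distance 2 of these blocks. Condition on such a $\xi_1$.

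Split the white noise of $\xi_2$ among the unit cubes $v$, giving $\sigma_2\xi_2=\sum_v\xi^v$ with independent terms. Call $v$ *quiet* if $\|\xi^v\|_{C^2(\mathbb R^3)}\le\eta/100$. Call it *open* if it and its 26 neighbours are quiet. Open cubes in a floor are favourable.

Fix $\sigma_2>0$ small enough for the usual Peierls contour count to give two facts. First, a given cube is in an infinite open cluster of its horizontal layer with probability at least $\frac34$. Second, with probability tending to 1 as $\ell\to\infty$, all open paths of diameter at least $\frac12\sqrt\ell$ in a floor belong to a single open cluster of that floor, its *main cluster*. (Two such clusters would be separated by a chain of non-open cubes of comparable diameter.)

*Rods.* A *rod* is a vertical column of cubes from the floor of $K_y$ to that of $K_{y+e_i}$, ends included. It is *successful* if its cubes are favourable and each end is joined, by favourable cubes in its floor, to an open path of diameter at least $\frac12\sqrt\ell$.

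Take a rod at least $2\sqrt\ell$ from the edges of the common quarter. Up to translation, the possible functions $\chi\Delta$ are bounded in $C^3$ and supported in a fixed bounded set. Appendix B then gives a box $O$, containing the rod and its neighbouring cubes, such that

$$\Big\|\sum_{v\subset O}\xi^v-\chi\Delta\Big\|_{C^2(\mathbb R^3)}\le\eta/4\tag{A2}$$

with probability at least $\gamma'>0$. Neither $\gamma'$ nor the size of $O$ depends on $\ell$.

Independently of (A2), with probability at least $\frac12$, both ends of the rod are joined to distance $\sqrt\ell$ in their floors by paths that would be open if all cubes of $O$ were counted as quiet. When both events occur, on any cube of the rod or of these paths,

$$a-a^0=\Big(\sum_{v\subset O}\xi^v-\chi\Delta\Big)-(1-\chi)\Delta+(\text{at most 27 quiet terms}).$$

This has norm less than $\eta$. Away from $O$ the paths are truly open, so for large $\ell$ the rod is successful. Trials spaced $4\sqrt\ell$ apart are independent, and their number tends to infinity with $\ell$. A successful rod therefore exists with probability tending to 1.

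*Clusters.* Call $y$ *present* if the four floors exist, each has a unique main cluster, and there is a successful rod to each of the three upper floors. The probability of presence can be made as near 1 as desired. Presence depends only on the white noises near the four blocks, so its range of dependence in $y$ is bounded by an absolute constant.

For present $y$, let $\mathcal C_y$ be the face-connected component of favourable cubes in its floor that contains the main cluster. Add to it the cubes lying strictly between floors on three chosen successful rods, one to each upper floor. Because the quarters are different, the sets $\mathcal C_y$ are disjoint. Each is connected and has at most $\ell^2+6Z$ cubes. If $y$ and $y+e_i$ are both present, their clusters share a face. Put $N_*=2(\ell^2+6Z)$.

*The hierarchy.* Group the indices $y$ into nested lattice boxes of sides $L^i$. Call a box present if at most one of its $L^3$ sub-boxes is absent. An absent box of side $L^i$ contains $2^i$ absent points, forming one of at most $L^{6\cdot2^i}$ possible sets. A fixed fraction of the points of any such set have independent presence events. So if presence is likely enough, a union bound shows that all the boxes $[0,L^i)^3$ are present with probability at least $\frac12$.

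On this event retain these boxes, their present sub-boxes, and so on down to single indices. The cells are as follows.

- The retained boxes of side $L^i$ give the cells of level $m_0+1+i$, adjacent when the boxes share a face.
- The cubes of the retained clusters give the cells of level $m_0$, adjacent when they share a face. Each consists of the $L^{3m_0}$ sites $x$ with $\delta x$ in the half-open cube.
- The lower levels come from repeatedly dividing these cubes into $L^3$ equal parts.

This has the form (7). The boxes $[0,L^i)^3$, continued downwards by any nested cells, supply the sequence $Q_m$.

Points $\boldsymbol\rho\in\mathcal C_y$ and $\boldsymbol\rho'\in\mathcal C_{y'}$ obey $|y-y'|\le\mathrm{const}\cdot(1+|\boldsymbol\rho-\boldsymbol\rho'|)$, with an absolute constant. Hence a ball of radius $L^j$ in the lattice of sites meets an absolutely bounded number of cells of level $j+1$. Each holds at most $2^{j+1}$ sites of a witness set. Since $L^\alpha\ge4$, summing over $j$ gives (17).

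## *Appendix B. Two Gaussian estimates*

*Prescribed shapes have positive probability.* Every smooth compactly supported $u$ can be approximated in $C^2(\mathbb R^3)$ by functions $q*u'$ with $u'$ smooth and compactly supported. Indeed $\hat q$ is analytic, and so nonzero almost everywhere. One takes $\hat u'=\hat u\,\hat q^*/(|\hat q|^2+s)$ with $s>0$ small, and then truncates $u'$.

The support of a centred Gaussian measure is the closure of its Cameron–Martin space [Bogachev 1998, Theorem 3.6.1]. So if $W_O$ is white noise restricted to a box $O$ containing the support of $u'$, then $q*W_O$ has positive probability of lying in any given $C^2$ neighbourhood of $q*u'$.

If approximation is needed only on a cube $I$, it is enough that $O$ contain the $1/100$-neighbourhood of $I$, since more distant noise has no effect there. For a precompact family of targets, a finite net makes both the box and the lower bound on the probability uniform.

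*Justification of (18).* By Sobolev's inequality and (1), the mean $C^2$ norm of $\psi_0+\nu_{\rm out}$ on a unit cube is bounded. The bound is independent of $n$, because derivatives of $\nu_{\rm out}$ have variances no greater than those of $\nu$. For a unit cube $u$ of $\Omega_0$, put

$$Y_u=\sum_{x\in F}\|\psi_0+\nu_{\rm out}\|_{C^2(u+Px)} .$$

This is a supremum of centred real Gaussian variables. Each is a sum, over $x\in F$, of the real part of a phase factor times one derivative at one point of $u+Px$.

In the maximum norm, $|Px-Px'|\ge|x-x'|/3$ for every $n$. By (1), (17) and the finite range of $\nu_{\rm out}$, these variables therefore have variances at most $\mathrm{const}\cdot|F|$. Gaussian concentration states that a supremum $Y$ of centred Gaussian variables with variances at most $s^2$ obeys $\langle e^{Y-\langle Y\rangle}\rangle\le e^{s^2/2}$. Hence $\langle e^{Y_u}\rangle\le e^{C_3|F|}$, with $C_3$ depending only on $A,\alpha,L$ and the law of $\nu$.

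By convexity the same bound holds with $Y_u$ replaced by its average over $u$. If all of $F$ is noisy, that average is at least $(H-A)|F|$. The probability of this is at most $e^{(C_3+A-H)|F|}$, and taking $H=C_3+A+\log(2/\varepsilon_0)$ gives (18).
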